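\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\U}{\mathcal U}
\newcommand{\D}{\mathcal D}

\begin{document}

\title{\textbf{Chaotic dynamics for the forced pendulum,\\ for all values of the parameters}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

In this work we prove that the driven pendulum
\[
x''+a\sin x=B\cos\omega t
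\]
is chaotic for \emph{every} choice of nonzero real numbers $a,B,\omega$, in the sense that its Poincar\'e map has a Smale horseshoe. The same is true when the right-hand side is any nonzero periodic trigonometric polynomial with mean value zero (Theorem \ref{th-main}). Thus the unforced pendulum is the only equation of this class which is not chaotic. No parameter is assumed small or large, and the proof uses no computer.

Our starting point is the last chapter of Pireddu's thesis \cite{Pi}. There, the method of stretching along the paths gives horseshoes for some periodically forced planar systems, including an equation of the form $x''+g(x)=p(t)$. The coefficients must be close to step functions and one must be free to choose the switching times (see \cite{CY} for a recent result on switching systems). The thesis ends by leaving more general time dependence to a finer analysis or to the computer. The underlying question is whether a \emph{given} forced oscillator, with nothing left to adjust, can be proved chaotic.

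The pendulum is the classical test case \cite{Ma}, and the available methods all restrict the parameters. Melnikov's method \cite{Me} needs a small amplitude. The theory of exponentially small splitting \cite{DS,GOS} needs a high frequency. Variational methods \cite{BS} apply under a nondegeneracy condition which holds for generic forcing terms, but is hard to check for a prescribed one. Computer-assisted proofs such as \cite{BCGH} concern particular parameters. Very recently, topological criteria for rotational chaos have been applied to the driven pendulum \cite{PP,CLP}. They reduce the problem to conditions on the Poincar\'e map, which must be verified for the parameters under study. To our knowledge, the existence of exceptional values of $(a,B,\omega)$ had not been ruled out.

We look for chaos among the solutions which make $n$ turns per period of the forcing, and we let $n\to\infty$ with the equation fixed. This region is almost filled by invariant tori \cite{Le,Yo}. The $n$-th resonance is thinner than any exponential in $n$, and the splitting of its separatrices is far smaller still. We do not estimate the splitting. We show instead that the Poincar\'e map can be continued to a remote complex region, where it converges to an \emph{entire} automorphism of $\C^2$. If the separatrices coincided, this automorphism would violate Liouville's theorem.

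Several ideas are borrowed. Following the separatrices of a near-identity map up to their complex singularity is Lazutkin's strategy for the standard map \cite{La}, completed by Gelfreich \cite{Ge}. The final contradiction is a version, at a parabolic point, of Ushiki's theorem that entire automorphisms have no saddle connections \cite{Us}; see also \cite{Su}. Complex turning points are classical in the study of adiabatic invariants \cite{Sl}, and comparing solutions of the Hamilton--Jacobi equation through their Fourier coefficients is in the spirit of \cite{Sa}. What is new is that, at high energy, the forced pendulum always enters a regime where these ideas apply.

In Section \ref{sec-maps} we prove a general criterion for the crossing of separatrices, which needs only rough estimates. In Section \ref{sec-ode} we state the main result and verify the criterion for the pendulum.

\section*{Notations}

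We denote by $\A=(\R/2\pi\Z)\times\R$ the cylinder. The letters $C,c$ stand for positive constants independent of $n$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $n\to\infty$ and are uniform in the other variables. We write $f\asymp g$ if $cg\le f\le Cg$. The index $n$ is often omitted, and images under a map are marked by a hat.

Two analytic arcs \emph{cross} if, in suitable coordinates, they are the graphs of two functions whose difference changes sign. A \emph{horseshoe} of a surface diffeomorphism is a hyperbolic invariant Cantor set of some iterate, on which that iterate is conjugate to the two-sided Bernoulli shift on two or more symbols.

\section{Search of crossings for maps close to the pendulum}\label{sec-maps}

The time-one map of the equation $X''=\mu^2\sin X$ has coincident separatrices. Those of the standard map with the same small parameter $\mu^2$ cross. The difference between the two maps becomes visible when the imaginary part of the angle is about $\log(1/\mu^2)$. In this section we turn this observation into a criterion.

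\subsection{Definitions and main result}

Let $\mu=\mu_n$ and $\delta=\delta_n$ be positive and tend to $0$. Let $\ell_n,c_n$ be real, with $\mu\ell_n\to0$ and $c_n\to0$. Besides the coordinates $(\psi,Y)$ of $\C^2$ we use $(\varphi,Y)$ and $(z,Z)$, where
\[
\varphi=\psi-i(\ell_nY+c_n),\qquad z=-i\varphi+\log(\mu^2/2),\qquad Z=-iY .
\]
We also set $\varrho=\mu\,e^{\im\varphi/2}$.

\begin{definition}\label{def-pl}
A sequence $(F_n)$ of holomorphic maps from open subsets of $\C^2$ to $\C^2$ is \emph{pendulum-like} if the following conditions hold.
\begin{itemize}
\item[$(H1)$] In the coordinates $(\psi,Y)$, the map $F_n$ commutes with the translation by $(2\pi,0)$. It induces an embedding of the real annulus $\{|Y|\le1\}\subset\A$ into $\A$, for which $F_n^*(Y\,d\psi)-Y\,d\psi$ is exact.
\item[$(H2)$] For some fixed $\varrho_0>0$, the map $F_n$ is defined on the region $\im\varphi\ge-3$, $\varrho\le\varrho_0$, $|Y|\le10\varrho$, and there
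\begin{equation}\label{eq-outer}
\begin{split}
\hat\varphi&=\varphi+Y+O\big((\delta+\varrho)\varrho\big),\\
\hat Y&=Y+\mu^2\sin\varphi+O\big((\delta+\varrho)\varrho^2\big).
\end{split}
\end{equation}
\item[$(H3)$] In the coordinates $(z,Z)$, every compact subset of $\C^2$ lies in the domain of $F_n$ for $n$ large, and $F_n$ converges locally uniformly to a holomorphic automorphism $F_\infty$ of $\C^2$.
\end{itemize}
\end{definition}

\begin{theorem}\label{th-cr}
Let $(F_n)$ be pendulum-like. For all large $n$, the map $F_n$ has a real hyperbolic fixed point close to $(\psi,Y)=(0,0)$, whose stable and unstable manifolds in $\A$ cross.
\end{theorem}

The proof is given in Subsection \ref{sub-pf}, after two lemmas.

\subsection{The complex separatrices}

On the line $\mathcal L=\{s\in\C:\im s=-\pi/(2\mu)\}$, the function $X(s)=4\arctan(ie^{\mu s})$ is real and increases from $0$ to $2\pi$. It satisfies
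\begin{equation}\label{eq-X}
X''=\mu^2\sin X,\qquad e^{-iX}=\coth^2(\mu s/2),\qquad X'=\frac{-2i\mu}{\sinh\mu s}\,.
\end{equation}
For a large constant $M$, we define
\begin{gather*}
\U=\{s:\re s<|\im s|-M\},\qquad \mathcal C=\{s:|\re s|<-\im s-M\},
\end{gather*}
and we call $\U_n$ and $\mathcal C_n$ their intersections with the strip $|\im s|<2/\mu$. The function $X$ continues analytically from $\mathcal L$ to $\U_n$ and to $-\U_n$. The two continuations agree on the connected set $\mathcal C_n\subset\U_n\cap(-\U_n)$.

Let $\rho(s)=\mu|\coth(\mu s/2)|$, which is the value of $\varrho$ at $\varphi=X(s)$. On $\pm\,\U_n$ we have $\im X\ge-1$ and $|X'|\le4\rho$. For $s\in\U_n$ and $k\le0$, formulas \eqref{eq-X} give
\begin{equation}\label{eq-size}
\rho(s+k)\asymp\mu+\frac1{|s|+|k|}\,,\qquad |X'(s+k)|\asymp\rho(s+k)\,e^{\mu(\re s+k)} .
\end{equation}
Moreover, for $j\le3$ we have $X^{(j+1)}=O(\rho^j|X'|)$ within distance $1$ of $\pm\,\U_n$. None of these constants depends on $M$.

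\begin{lemma}\label{lem-sep}
Assume $(H2)$. There is $c_0>0$ such that, if $M$ is fixed large enough and $n$ is large, then for each $s\in\U_n$ there is exactly one backward orbit $(\varphi_k,Y_k)_{k\le0}$ of $F_n$ with $\varphi_0=X(s)$ and
\begin{equation}\label{eq-norm}
\sup_k\,\max\Big\{|\varphi_k-X(s+k)|,\ \frac{|Y_k-X'(s+k)|}{\rho(s+k)}\Big\}\le c_0 .
\end{equation}
The supremum is $O(\delta+\rho(s))$, and $\gamma^u(s):=(\varphi_0,Y_0)$ is holomorphic in $s$. If $\mu|s|\le1.9$, then $(\varphi_{-1},Y_{-1})=\gamma^u(g^u(s))$, where $g^u$ is holomorphic and
\[
g^u(s)=s-1+O(\delta+\rho(s)).
\]
The same statements hold on $-\U_n$ for forward orbits. They define $\gamma^s$ and $g^s(s)=s+1+O(\delta+\rho(s))$, with $F_n\circ\gamma^s=\gamma^s\circ g^s$.
\end{lemma}

\begin{proof}
Put $X_k=X(s+k)$, $y_k=X'(s+k)$, $\rho_k=\rho(s+k)$ and $\Delta=\delta+\rho(s)$. Put also
\[
w_k=y_k-y_{k-1},\qquad Q_k=\frac{w_{k+1}-w_k}{y_k}=\mu^2\cos X_k+O(\rho_k^3).
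\]
Write $\varphi_k=X_k+v_k$ and $Y_k=y_k+u_k$. The polydisc $|v_k|\le1$, $|u_k|\le\rho_k$ lies in the region of $(H2)$. The equations for an orbit read
\begin{equation}\label{eq-lin}
u_{k+1}=u_k+Q_kv_k+f_k,\qquad v_{k+1}=v_k+u_{k+1}+g_k\qquad(k<0).
\end{equation}
Here $f_k,g_k$ are holomorphic functions of $(v_k,u_k)$ on the polydisc. Since $\rho_k\le C\rho(s)$, \eqref{eq-outer} and Taylor's formula for $X$ give
\begin{equation}\label{eq-fg}
\begin{split}
f_k&=\mu^2\big[\sin(X_k+v_k)-\sin X_k-v_k\cos X_k\big]+O(\Delta\rho_k^2),\\
g_k&=O(\Delta\rho_k).
\end{split}
\end{equation}

We first solve \eqref{eq-lin}, with $v_0=0$, when $f_k,g_k$ are given numbers such that $|f_k|\le E\rho_k^2$ and $|g_k|\le E\rho_k$. In terms of $e_k=y_ku_k-w_kv_k$, system \eqref{eq-lin} is equivalent to
\[
e_{k+1}-e_k=y_kf_k-w_{k+1}g_k,\qquad
\frac{v_{k+1}}{y_{k+1}}-\frac{v_k}{y_k}=\frac{e_{k+1}+y_{k+1}g_k}{y_ky_{k+1}}\,.
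\]
For a bounded solution, $e_k\to0$ as $k\to-\infty$. Hence $e_k$ is obtained by summing the first relation from $-\infty$, and $v_k$ by summing the second one from $0$. By \eqref{eq-size},
\begin{align}
|e_k|&\le CE\sum_{i<k}|y_i|\rho_i^2\le CE\,|y_k|\rho_k,\notag\\
|v_k|&\le CE\,|y_k|\sum_{k\le i<0}\frac{\rho_i}{|y_i|}\le CE\,\rho_k\min\{|k|,1/\mu\}\le CE.\label{eq-v}
\end{align}
Consequently $u_k=(e_k+w_kv_k)/y_k=O(E\rho_k)$. So there is a unique bounded solution, and its norm, in the sense of \eqref{eq-norm}, is at most $CE$.

Now substitute \eqref{eq-fg} into this solution operator. The resulting map sends the ball of radius $r\le c_0$ into the ball of radius $C(\Delta+r^2)$. By Cauchy's estimates, its Lipschitz constant is at most $C(\Delta+c_0)$. Choose $c_0$ small, then $M$ large, then $n$ large. We obtain a contraction, whose fixed point has norm $O(\Delta)$ and is holomorphic in $s$.

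By \eqref{eq-v}, $v_{-1}=O(\Delta\rho(s))$. If $\mu|s|\le1.9$, then $|X'(s)|\asymp\rho(s)$, so that $\varphi_{-1}=X(s')$ with $s'=s-1+O(\Delta)\in\U_n$. The shifted orbit satisfies \eqref{eq-norm} relative to $s'$. By uniqueness, $(\varphi_{-1},Y_{-1})=\gamma^u(s')$.

For forward orbits the proof is the same, with $e_k$ summed from $+\infty$.
\end{proof}

\subsection{The Gluing Lemma}

Let $z_0(s)=\log2-i\pi-2\log(is)$, where the logarithm is real on the negative imaginary $s$-axis and is continued from there to $\U$ and to $-\U$. By \eqref{eq-X}, this is the limit of the $z$-coordinate of $\varphi=X(s)$. Each of the two continuations is injective.

\begin{lemma}[Gluing Lemma]\label{lem-glue}
Let $F$ be a holomorphic automorphism of $\C^2$. Let $\gamma^u:\U\to\C^2$ and $\gamma^s:-\U\to\C^2$ be holomorphic maps of the form
\[
s\mapsto\big(z_0(s),\,-2/s+O(|s|^{-2})\big).
\]
Assume that
\[
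F\circ\gamma^u\circ g^u=\gamma^u,\qquad F\circ\gamma^s=\gamma^s\circ g^s,
\]
where $g^u,g^s$ are holomorphic self-maps of $\U$ and $-\U$, with $g^u(s)=s-1+O(1/|s|)$ and $g^s(s)=s+1+O(1/|s|)$. Then $\gamma^u$ and $\gamma^s$ are not identical on $\mathcal C$.
\end{lemma}

\begin{proof}
We begin with the usual construction of a Fatou coordinate for $g=g^u$. For $M_1$ large, the sector $\U_1=\{\re s<\frac12|\im s|-M_1\}$ is mapped into itself. On it $g'=1+O(|s|^{-2})$ and $|g^k(s)|\ge c(|s|+k)$. Hence the derivatives $(g^k)'$ converge uniformly. For a fixed $s_0\in\U_1$, the function $\Phi(s)=\lim_k\,(g^k(s)-g^k(s_0))$ satisfies
\[
\Phi\circ g=\Phi-1,\qquad\Phi'(s)=1+O(1/|s|),\qquad\Phi(s)=s+O(\log|s|).
\]
Thus $\Phi$ is injective if $M_1$ is large. By Rouch\'e's theorem, its image contains a sector $\U_2=\{\re s<\frac14|\im s|-M_2\}$.

On $\U_2$, the map $\Gamma^u=\gamma^u\circ\Phi^{-1}$ is an injective immersion with $\Gamma^u(s)=F(\Gamma^u(s-1))$. Since $F$ is an automorphism, this identity extends $\Gamma^u$ to an injective holomorphic immersion of $\C$ into $\C^2$. In the same way $\gamma^s$ gives an injective immersion $\Gamma^s:\C\to\C^2$, with $\Gamma^s(s+1)=F(\Gamma^s(s))$. The second component of $\Gamma^u$ tends to $0$ as $s\to\infty$ in $\U_2$. That of $\Gamma^s$ tends to $0$ as $s\to\infty$ in $-\U_2$.

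Assume that $\gamma^u=\gamma^s$ on $\mathcal C$. Take two copies of $\C$. Identify a point $s$ of the first with a point $s'$ of the second whenever $\Gamma^u$ near $s$ and $\Gamma^s$ near $s'$ parametrize the same germ of curve. This relation is nonempty, and it is the graph of a biholomorphism between open sets. It is also closed, because two germs of smooth complex curves with a non-isolated intersection coincide. The quotient $\mathcal X$ is therefore a connected Hausdorff Riemann surface, which contains both copies of $\C$.

By the uniformization theorem, a connected Riemann surface which contains a copy of $\C$ is either that copy or the sphere. The sphere is excluded, since $\Gamma^u$ and $\Gamma^s$ define a nonconstant holomorphic map $\mathcal X\to\C^2$. So each copy is the whole of $\mathcal X$, and $\Gamma^u=\Gamma^s\circ h$ for an automorphism $h$ of $\C$. By injectivity, $h(s+1)=h(s)+1$, so that $h$ is a translation.

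It follows that the second component of $\Gamma^u$ tends to $0$ at infinity in $\U_2$ and in a translate of $-\U_2$. These two sets cover a neighborhood of infinity. By Liouville's theorem that component vanishes identically, which contradicts the form of $\gamma^u$.
\end{proof}

\subsection{Proof of Theorem \ref{th-cr}}\label{sub-pf}

\emph{Step 1: the real separatrices.} We have $\varphi-\psi=o(1)$ when $Y=O(\mu)$, and $\mu\ell_n\to0$. Hence \eqref{eq-outer} also holds with $\psi$ in place of $\varphi$ on the set $|\im\psi|\le2$, $|Y|\le7\mu/2$, after enlarging the sequence $\delta_n\to0$. In the variables $(\psi,\tilde Y)=(\psi,Y/\mu)$ this reads
\[
F_n(\psi,\tilde Y)=(\psi,\tilde Y)+\mu\big[(\tilde Y,\sin\psi)+o(1)\big].
\]
By Cauchy's estimates the error is $C^1$-small on real points. So a fixed small neighborhood of the origin in these variables contains a unique fixed point $O$, which is hyperbolic and tends to the origin. An orbit which stays in this neighborhood in the past (in the future) belongs to the local unstable (stable) manifold of $O$.

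For $s$ within distance $1/(100\mu)$ of $\mathcal L$, the proof of Lemma \ref{lem-sep} uses only the set just mentioned. Thus the lemma holds for such $s$ in the coordinates $(\psi,Y)$ too. By uniqueness, the orbits are real when $s\in\mathcal L$. We obtain two real analytic graphs $Y=Y^u(\psi)$ and $Y=Y^s(\psi)$ over $J=[\pi-1,\pi+1]$. They are arcs of the unstable and stable manifolds of $O$ in $\A$. Away from the ends of $J$, the map $F_n$ sends each graph into itself, moving its points to the right by an amount $\asymp\mu$.

\emph{Step 2: the graphs cross or coincide.} Suppose that $Y^u-Y^s$ does not change sign on $J$ and is not identically zero. Let $I$ be the vertical segment at $\psi=\pi$ joining the two graphs, with ends $z^s$ and $z^u$. Its image $F_n(I)$ lies between the graphs and to the right of $I$. By analyticity, the region between the graphs delimited by $I$ and $F_n(I)$ has positive area.

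Write $F_n^*(Y\,d\psi)-Y\,d\psi=dG$. Integrating this identity along the unstable manifold from $O$ to $z^u$, we find that the integral of $Y\,d\psi$ from $z^u$ to $F_n(z^u)$ is $G(z^u)-G(O)$. Likewise, the integral along the stable manifold from $z^s$ to $F_n(z^s)$ is $G(z^s)-G(O)$. Finally, the integrals over $F_n(I)$ and over $I$ differ by $G(z^u)-G(z^s)$. So the integral of $Y\,d\psi$ around the region vanishes, a contradiction.

\emph{Step 3: the graphs do not coincide.} Assume that $Y^u\equiv Y^s$ for infinitely many $n$, and restrict to these $n$. Each point of the common graph near $\psi=\pi$ has a full orbit which is $o(1)$-close, in the norm \eqref{eq-norm}, to $(X,X')(s+k)$ for some $s\in\mathcal L$. Passing to the coordinate $\varphi$ changes the angles by $o(1)$, and hence changes $s$ by $o(1/\mu)$. The uniqueness in Lemma \ref{lem-sep} now gives $\gamma^u=\gamma^s$ on an arc contained in $\mathcal C_n$. By the identity theorem, $\gamma^u=\gamma^s$ on $\mathcal C_n$.

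Write $\gamma^u$ and $\gamma^s$ in the coordinates $(z,Z)$. For fixed $s$ we have $\rho(s)\to2/|s|$ and $-iX'(s)\to-2/s$. By Lemma \ref{lem-sep} and Montel's theorem, along a subsequence $\gamma^u,g^u$ converge locally uniformly on $\U$, and $\gamma^s,g^s$ on $-\U$. By $(H3)$, the limits satisfy all the assumptions of Lemma \ref{lem-glue} with $F=F_\infty$. But they agree on $\mathcal C$, a contradiction. \qed

\section{The forced pendulum}\label{sec-ode}

\subsection{Chaotic solutions at high energy}

We consider the equation
\begin{equation}\label{eq-p}
x''+a\sin x=p(t),
\end{equation}
with $p$ of period $T$, and its Poincar\'e map $\Psi:\A\to\A$, which sends $(x(0),x'(0))$ to $(x(T),x'(T))$. Our main result is the following.

\begin{theorem}\label{th-main}
Let $a\ne0$ and let $p$ be a nonzero real $T$-periodic trigonometric polynomial with mean value zero. For infinitely many positive integers $n$, equation \eqref{eq-p} has a solution with
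\[
x(t+T)=x(t)+2\pi n
\]
which gives a hyperbolic fixed point of $\Psi$ whose stable and unstable manifolds cross. If $p(t)=B\cos(2\pi t/T)$ with $B\neq0$, this holds for all large $n$. In every case $\Psi$ has a horseshoe.
\end{theorem}

The last assertion follows from the first by two known results. By Burns and Weiss \cite{BW}, if the stable and unstable manifolds of a hyperbolic fixed point of a smooth surface diffeomorphism cross, then some iterate has a compact invariant set on which it is semi-conjugate to the shift on two symbols. By Katok \cite{Ka} (see \cite[Theorem S.5.9]{KH}), a $C^2$ surface diffeomorphism has a horseshoe in every neighborhood of a compact invariant set of positive entropy. Both results involve the map only near a compact set, so they apply on $\A$.

\begin{corollary}
Let $a$ and $p$ be as in Theorem \ref{th-main}.
\begin{itemize}
\item[$(i)$] The map $\Psi$ has a compact invariant set of positive topological entropy. For every $m\ge2$, some iterate of $\Psi$ induces chaotic dynamics on $m$ symbols in the sense of \cite[Definition 2.1.2]{Pi}.
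\item[$(ii)$] The Poincar\'e map of $x''+\nu x'+a\sin x=q(t)$ has a horseshoe whenever $q$ is $T$-periodic and $|\nu|+\int_0^T|q-p|\,dt$ is small enough.
\end{itemize}
\end{corollary}

\begin{proof}
A suitable iterate of the shift contains the shift on $m$ symbols, and the corresponding cylinder sets give $(i)$. Under the perturbations in $(ii)$, the Poincar\'e map changes little in the $C^1$ topology on compact sets, and hyperbolic sets persist.
\end{proof}

The rest of the section is devoted to the first two assertions of Theorem \ref{th-main}.

\subsection{Complex time}

Rescaling time and, if needed, replacing $x$ by $x+\pi$, we assume that $T=2\pi$ and $a>0$. Let $P$ be a real trigonometric polynomial with $P''=p$, and let $d\ge1$ be its degree. After a translation of time,
\[
P'(t)=A\cos dt+\text{terms of lower degree},\qquad A>0 .
\]
With $v=x'-P'(t)$, equation \eqref{eq-p} is the Hamiltonian system of
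\[
H(t,x,v)=\tfrac12v^2+P'(t)v-a\cos x .
\]
For a large integer $n$, we set
\[
\theta(t)=nt+P(t),\qquad y(t)=\theta'(t)=n+P'(t),\qquad\lambda=\frac1d\log\frac{2n}A\,.
\]
For $t=i\lambda+s$ in the closed upper half-plane we have
\begin{equation}\label{eq-as}
\frac{y(t)}n=1+e^{-ids}+o\big(1+|e^{-ids}|\big),\qquad
\frac{P(t)}n=\frac id\,e^{-ids}+o\big(1+|e^{-ids}|\big).
\end{equation}
Hence the zeros of $y$ are points $t_j$, $j\in\Z$, and their conjugates, with $t_{j+d}=t_j+2\pi$ and
\[
t_j=r_j+i\lambda+o(1),\qquad r_j=\frac{(2j-1)\pi}d\,,\qquad y'(t_j)=idn\,(1+o(1)).
\]
The critical values of $\theta$ are the numbers $\theta_j=\theta(t_j)=\alpha_j+i\beta_j$ and their conjugates, where
\[
\alpha_j=n(r_j+o(1)),\qquad\beta_j=n(\lambda-1/d+o(1)).
\]
If $|y(t)|/n$ is small, then $t$ is close to some $t_j$ or to its conjugate. Near $t_j$ we have $|y|\asymp n|t-t_j|$ and $|\theta-\theta_j|\asymp n|t-t_j|^2$. Therefore, for all $t\in\C$,
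\begin{equation}\label{eq-y}
|y(t)|^2\ge cn\,\min\big\{n,\ \dist(\theta(t),\text{critical values})\big\}.
\end{equation}

Let $\Pi$ be the complex plane deprived of the vertical slits $\{\alpha_j+is:s\in\R,\ |s|\ge\beta_j\}$. From now on $\theta$ also denotes a variable in $\Pi$.

\begin{lemma}\label{lem-turn}
For $n$ large, the inverse of $\theta|_\R$ extends to a holomorphic function $t(\theta)$ on $\Pi$, and $t(\theta)=t_j+O(n^{-1/2})$ if $|\theta-\theta_j|\le3$. Let
\[
\kappa_j=\int e^{i\theta}\,\frac{d\theta}{y}\,,
\]
where the path comes down from $+i\infty$ on the left of the slit issuing from $\theta_j$, turns below $\theta_j$, and goes back on the right. Then
\begin{equation}\label{eq-kappa}
\kappa_j=\sqrt{\frac{2\pi}{dn}}\;e^{i\theta_j}\,(1+o(1)).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq-y}, a lift by $\theta$ of a compact path in $\Pi$ has finite length and stays away from the zeros of $y$. So the inverse continues along every path, and it is single-valued because $\Pi$ is simply connected.

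On the segment $t=t_j-i\ell$, $0<\ell\le\im t_j$, \eqref{eq-as} gives
\[
y=n(1-e^{-d\ell})(1+o(1)),\qquad\re\theta=\alpha_j+o(n).
\]
Thus the image of this segment rises monotonically from the real axis to $\theta_j$, inside $\Pi$. Consequently, near $\theta_j$, the function $t(\theta)$ is the branch of
\[
\theta-\theta_j=\tfrac12\,idn\,(t-t_j)^2(1+o(1))
\]
for which $t-t_j$ points downward when $\theta-\theta_j$ does. The left and right sides of the slit then correspond to the negative and positive real directions of $t-t_j$.

Take the path of integration at a distance between $1$ and $3$ from the slit. By \eqref{eq-y}, dominated convergence applies to $\sqrt n\,e^{-i\theta_j}\kappa_j$. The limit is $\int_\R e^{-du^2/2}\,du$, which proves \eqref{eq-kappa}.
\end{proof}

We put $K=\kappa_1+\dots+\kappa_d$. Given $c_1\in(0,1]$, we call $n$ \emph{admissible} if
\[
|K|\ge c_1\max_j|\kappa_j| .
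\]
If $d=1$, every large $n$ is admissible.

\begin{lemma}\label{lem-adm}
If $c_1$ is small enough, then among any $d$ consecutive large integers at least one is admissible.
\end{lemma}

\begin{proof}
Regarding $n$ as a real parameter, we have $d\theta_j/dn=t_j$, because $y(t_j)=0$. Hence, by \eqref{eq-kappa},
\[
\kappa_j(n+l)=\kappa_j(n)\,e^{-l\lambda}e^{ilr_j}(1+o(1)),\qquad0\le l<d .
\]
The numbers $e^{ir_1},\dots,e^{ir_d}$ are distinct, so the Vandermonde matrix $(e^{ilr_j})$ is invertible. Thus $e^{l\lambda}|K(n+l)|\ge c\max_j|\kappa_j(n)|$ for some $l$, which is the claim.
\end{proof}

\subsection{A normal form near the resonance}

We look for solutions of the Hamilton--Jacobi equation $S_t+H(t,x,S_x)=0$ of the form
\[
S=(n+\eta)x-\tfrac12(n+\eta)^2t-(n+\eta)P(t)+W .
\]
Using $\theta$ as independent variable, the equation becomes
\begin{equation}\label{eq-HJ}
W_\theta+W_x=\frac1y\Big(a\cos x-\eta W_x-\tfrac12W_x^2\Big).
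\end{equation}
We solve it separately between any two consecutive slits. Let $m_j(s)$ be equal to $-1$ for $|s|\le\beta_j-3$, equal to $1$ for $|s|\ge\beta_j-1$, and affine in $|s|$ in between. Define
\[
\D_j=\big\{\theta:\ \alpha_j+m_j(\im\theta)<\re\theta<\alpha_{j+1}-m_{j+1}(\im\theta)\big\}\subset\Pi .
\]
This domain stays at distance at least $1$ from the critical values, so that $|y|\ge c\sqrt n$ on it. It is foliated by $1$-Lipschitz graphs over the imaginary axis, namely the convex combinations of its two boundary graphs. The segment
\[
\Sigma_j=\{\alpha_j+is:\ |s|\le\beta_j-3\}
\]
lies in $\D_{j-1}\cap\D_j$. Finally, we fix
\[
R=n^{1/20},\qquad e^\sigma=R\sqrt n,\qquad\varepsilon=n^{-1/3}.
\]

\begin{lemma}\label{lem-HJ}
For $n$ large, equation \eqref{eq-HJ} has solutions $W^j(\theta,x,\eta)$, holomorphic for $\theta\in\D_j$, $|\im x|<\sigma$, $|\eta|<R^2$. They are $2\pi$-periodic in $x$, real for real arguments, and $W^{j+d}(\theta+2\pi n,x,\eta)=W^j(\theta,x,\eta)$. For $|\im\theta|\le2n\lambda$ and $|\eta|\le R^2/2$ we have
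\begin{equation}\label{eq-W}
W^j_x=V^j_*+O(\varepsilon),\qquad V^j_*=O(R),\qquad W^j_\eta,\ W^j_{x\eta}=O(\varepsilon/R^2).
\end{equation}
Here $V^j_*$ does not depend on $\eta$, and on $\Sigma_j$
\begin{equation}\label{eq-jump}
V^{j-1}_*-V^j_*=\frac{ia}2\Big(\kappa_je^{i(x-\theta)}-\bar\kappa_je^{-i(x-\theta)}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Consider the Banach algebra of the series $V=\sum_kV_k(\theta,\eta)e^{ikx}$, with coefficients holomorphic on $\D_j\times\{|\eta|<R^2\}$, under the norm $\|V\|=\sum_ke^{\sigma|k|}\sup|V_k|$. For $N$ in this algebra, define $\mathcal GN$ by $(\mathcal GN)_0=0$ and
\[
(\mathcal GN)_k(\theta)=ik\int_{\pm i\infty}^\theta e^{-ik(\theta-\theta')}\,\frac{N_k(\theta')}{y(\theta')}\,d\theta'\qquad(\pm k>0).
\]
The integral is taken along the leaf through $\theta$, and it is holomorphic by Cauchy's theorem. On the leaf, the exponential has modulus $e^{-|k||\im(\theta-\theta')|}$. Hence $\|\mathcal GN\|\le Cn^{-1/2}\|N\|$.

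Let $V_*=\mathcal G(a\cos x)$, so that $\|V_*\|\le C_*R$. The map
\[
V\mapsto V_*-\mathcal G\big(\eta V+\tfrac12V^2\big)
\]
is a contraction of the ball $\|V\|\le2C_*R$, with Lipschitz constant $O(R^2/\sqrt n)$. Its fixed point satisfies $\|V-V_*\|=O(R^3/\sqrt n)=O(\varepsilon)$.

Set $W_k=V_k/(ik)$ for $k\ne0$. Define the mean value $W_0$ by
\[
\partial_\theta W_0=-\frac{(V^2)_0}{2y}\,,\qquad W_0=0\ \text{ at }\ \theta=\tfrac12(\alpha_j+\alpha_{j+1}).
\]
Then $W^j=\sum W_ke^{ikx}$ solves \eqref{eq-HJ}. Reality and periodicity follow from the uniqueness of the fixed point.

Since $|(V^2)_0|\le e^{-2\sigma}\|V\|^2=O(1/n)$, we have $W_0=O(\lambda/\sqrt n)=O(\varepsilon)$ for $|\im\theta|\le2n\lambda$. Thus $W^j$ and $W^j_x$ are within $O(\varepsilon)$ of functions independent of $\eta$, and Cauchy's estimates give \eqref{eq-W}.

Finally, the coefficient of $e^{ix}$ in $V_*$ is $\frac{ia}2e^{-i\theta}\int_{+i\infty}^\theta e^{i\theta'}d\theta'/y$. The paths used in $\D_{j-1}$ and in $\D_j$ combine into the path defining $\kappa_j$. The coefficient of $e^{-ix}$ is obtained by reflection, and \eqref{eq-jump} follows.
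\end{proof}

By Jacobi's theorem, the relations $v=S_x$, $\xi=S_\eta$, that is,
\begin{equation}\label{eq-coord}
v=n+\eta+W^j_x,\qquad\xi=x-\theta-\eta t+W^j_\eta,
\end{equation}
define two first integrals $(\xi,\eta)$ of the system for $\theta\in\D_j$. For real arguments they are coordinates on an annulus of $\A$. At a fixed time the form $v\,dx-(n+\eta)\,d\xi$ is exact, because $S-(n+\eta)\xi$ is periodic in $x$.

Let $T_j$ be the change from the integrals given by $W^{j-1}$ to those given by $W^j$, computed at the real time $\theta=\alpha_j$. It is real and exact symplectic. By the periodicity in Lemma \ref{lem-HJ}, the Poincar\'e map at a real time in $\D_0$, written in the coordinates given by $W^0$, is
\begin{equation}\label{eq-F}
F_n=T_\infty\circ T_d\circ\dots\circ T_1,\qquad T_\infty(\xi,\eta)=(\xi+2\pi\eta,\eta).
\end{equation}
Here we have subtracted $2\pi n$ from the angle, so that a fixed point of $F_n$ corresponds to a solution with $x(t+2\pi)=x(t)+2\pi n$. This map is conjugate to $\Psi$ on its annulus of definition.

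The next lemma is the key step. Fix $j\in\{1,\dots,d\}$. Let $t^\pm$ be the values of $t(\theta)$ at the ends $\alpha_j\pm i(\beta_j-3)$ of $\Sigma_j$. By Lemma \ref{lem-turn}, $t^\pm=r_j\pm i\lambda+o(1)$. Define
\[
q^+=\frac{ia}2\,\kappa_j\,e^{i(\xi+\eta t^+)},\qquad
q^-=-\frac{ia}2\,\bar\kappa_j\,e^{-i(\xi+\eta t^-)},\qquad Q=|q^+|+|q^-| .
\]

\begin{lemma}\label{lem-T}
Fix $L>0$. For $n$ large, $T_j$ extends holomorphically to the set $|\eta|<L$, $Q<L$. There it commutes with $\xi\mapsto\xi+2\pi$ and satisfies
\begin{equation}\label{eq-T}
\begin{split}
\hat\eta&=\eta+q^++q^-+O(\varepsilon Q),\\
\hat\xi&=\xi+b_j(\eta)-t^+q^+-t^-q^-+O(\lambda\varepsilon Q).
\end{split}
\end{equation}
The function $b_j$ is holomorphic, real on the real axis, and $O(\lambda\varepsilon)$.
\end{lemma}

\begin{proof}
Let $\theta\in\Sigma_j$, $t=t(\theta)$, $|\eta|<L$ and
\begin{equation}\label{eq-strip}
|\im(\xi+\theta+\eta t)|<\sigma-2 .
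\end{equation}
By \eqref{eq-W} and the contraction principle, the second relation in \eqref{eq-coord} for $W^{j-1}$ has a unique solution $x$ within distance $1$ of $\xi+\theta+\eta t$. The distance is in fact $O(\varepsilon/R^2)$. Likewise, the equation
\[
\hat\eta+W^j_x(\theta,x,\hat\eta)=\eta+W^{j-1}_x(\theta,x,\eta)
\]
has a unique solution with $|\hat\eta|\le R^2/2$. Then $\hat\xi$ is given by \eqref{eq-coord} for $W^j$. From \eqref{eq-W} and \eqref{eq-jump} we get
\begin{equation}\label{eq-loc}
\begin{split}
\hat\eta-\eta&=\frac{ia}2\Big(\kappa_je^{i(\xi+\eta t)}-\bar\kappa_je^{-i(\xi+\eta t)}\Big)+O(\varepsilon),\\
\hat\xi-\xi&=-t\,(\hat\eta-\eta)+O(\varepsilon).
\end{split}
\end{equation}

Since $d(\theta+\eta t)/d\theta=1+\eta/y=1+o(1)$, the points $\theta\in\Sigma_j$ which satisfy \eqref{eq-strip} for a given $(\xi,\eta)$ form an interval. As both pairs of coordinates are first integrals, $(\hat\xi,\hat\eta)$ is constant on that interval. We have thus extended $T_j$, for each $\eta$, to the whole closed horizontal strip bounded by the two lines
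\[
\mathcal L^\pm=\big\{\xi:\ \im(\xi+\eta t^\pm)=\mp(\beta_j+\sigma-6)\big\}.
\]
By \eqref{eq-kappa}, $|q^\pm|\asymp R$ on $\mathcal L^\pm$. Moreover, at every point,
\begin{equation}\label{eq-prod}
|q^+q^-|=|\kappa_j|^2e^{O(\lambda)},\qquad|\kappa_j|\le e^{-n}.
\end{equation}
So $q^\mp$ is negligible on $\mathcal L^\pm$, as is the smaller exponential in \eqref{eq-loc}. Using \eqref{eq-loc} at the two ends of $\Sigma_j$, we find that on both lines
\[
f_1:=\hat\eta-\eta-q^+-q^-=O(\varepsilon),\qquad
f_2:=\hat\xi-\xi+t^+q^++t^-q^-=O(\lambda\varepsilon).
\]

The functions $f_1,f_2$ are holomorphic and periodic in $\xi$. Estimate their Fourier coefficients of positive index on $\mathcal L^+$, and those of negative index on $\mathcal L^-$. In the strip we have $e^{-\dist(\xi,\mathcal L^\pm)}\asymp|q^\pm|/R$. Therefore, at distance at least $1$ from the two lines, and in particular where $Q<L$,
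\[
f_1=a_j(\eta)+O(\varepsilon Q),\qquad f_2=b_j(\eta)+O(\lambda\varepsilon Q).
\]
Here $a_j=O(\varepsilon)$ and $b_j=O(\lambda\varepsilon)$ are the mean values of $\hat\eta-\eta$ and $\hat\xi-\xi$ on the real $\xi$-axis.

It remains to absorb $a_j$ in the error. By exactness, $\int_0^{2\pi}\hat\eta\,\partial_\xi\hat\xi\,d\xi=2\pi\eta$ for real $\eta$, and hence for complex $\eta$. This gives
\[
2\pi a_j=-\int_0^{2\pi}(\hat\eta-\eta-a_j)\,\partial_\xi(\hat\xi-\xi)\,d\xi .
\]
Near the real axis $Q\le|\kappa_j|e^{O(\lambda)}$, so that $|a_j|\le|\kappa_j|^2e^{O(\lambda)}$. On the other hand, \eqref{eq-prod} shows that $Q\ge|\kappa_j|e^{-O(\lambda)}$ everywhere. Hence $a_j=O(\varepsilon Q)$.
\end{proof}

\subsection{Proof of Theorem \ref{th-main}}

Let $n$ be admissible. Write $K=-|K|e^{i\chi}$ with $\chi$ real, and set
\[
\mu^2=2\pi a|K|,\qquad k_j=\kappa_je^{-i\chi}/|K| .
\]
Then $\mu^2=O(e^{-n})$, $|k_j|\le1/c_1$ and $k_1+\dots+k_d=-1$. Let $\eta_0=O(\lambda\varepsilon)$ be the real zero near $0$ of $2\pi\eta+\sum_jb_j(\eta)$. We introduce the coordinates
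\[
\psi=\xi+\chi,\qquad Y=2\pi(\eta-\eta_0),\qquad\varphi=\psi-i\lambda\eta .
\]
They are as in Section \ref{sec-maps}, with $\ell_n=\lambda/2\pi$ and $c_n=\lambda\eta_0$. We claim that the maps \eqref{eq-F} are pendulum-like along any sequence of admissible $n$ for which the $k_j$ converge.

Condition $(H1)$ is clear from the construction. For the other two conditions, we rewrite Lemma \ref{lem-T} in the new coordinates:
\begin{equation}\label{eq-T2}
\begin{split}
\hat Y&=Y+2\pi(q^++q^-)+O(\varepsilon Q),\\
\hat\varphi&=\varphi+b_j(\eta)-(t^++i\lambda)q^+-(t^-+i\lambda)q^-+O(\lambda\varepsilon Q),
\end{split}
\end{equation}
where $t^++i\lambda=O(\lambda)$, $t^-+i\lambda=r_j+o(1)$ and
\[
2\pi q^+=\tfrac i2\,\mu^2k_j\,e^{i(\varphi+\eta(t^++i\lambda))},\qquad
2\pi q^-=-\tfrac i2\,\mu^2\bar k_j\,e^{-i(\varphi+\eta(t^-+i\lambda))}.
\]

\emph{Verification of $(H2)$.} Consider a point with $\im\varphi\ge-4$, $\varrho\le2\varrho_0$ and $|Y|\le20\varrho$, where $\varrho_0$ is small. Below, $\delta$ denotes a suitable sequence tending to $0$. Since $|\eta|\le|\eta_0|+C\varrho$, we have
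\[
2\pi q^-=-\tfrac i2\mu^2\bar k_je^{-i\varphi}+O\big((\delta+\varrho)\varrho^2\big).
\]
We also have
\[
2\pi q^+=\tfrac i2\mu^2k_je^{i\varphi}+o(\varrho^2),\qquad\lambda q^+=o(\varrho).
\]
Indeed, if $\varrho\le\lambda^{-2}$, this follows from $\lambda\eta=o(1)$ and $\mu^2|e^{i\varphi}|\le C\varrho^2$. If $\varrho>\lambda^{-2}$, both $q^+$ and $\mu^2e^{i\varphi}$ are at most $\mu^4\varrho^{-2}e^{O(\lambda)}=O(e^{-n})$.

Therefore $T_j$ increases $Y$ by
\[
\tfrac i2\mu^2\big(k_je^{i\varphi}-\bar k_je^{-i\varphi}\big)+O\big((\delta+\varrho)\varrho^2\big),
\]
and increases $\varphi$ by $b_j(\eta)+O((\delta+\varrho)\varrho)$.

Start now from a point in the region of $(H2)$ and apply $T_1,\dots,T_d$. The intermediate points stay in the larger region considered above. Their coordinates $\varphi$ and $Y$ differ from the initial ones by $O(\delta+\varrho)$ and $O(\varrho^2)$, respectively. Since $\sum k_j=-1$, the total increment of $Y$ is $\mu^2\sin\varphi+O((\delta+\varrho)\varrho^2)$. Including $T_\infty$, the total increment of $\varphi$ is
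\[
2\pi\eta+\sum_jb_j(\eta)+O\big((\delta+\varrho)\varrho\big).
\]
By the choice of $\eta_0$ and Cauchy's estimate for $b_j'$, the first two terms add up to $Y(1+o(1))$. This proves \eqref{eq-outer}.

\emph{Verification of $(H3)$.} Let $(z,Z)$ range over a compact set. Then $\eta=iZ/2\pi+o(1)$ and $q^-$ are bounded, while $\lambda q^+$ and $b_j$ tend to $0$. So Lemma \ref{lem-T} applies with a suitable $L$. Denote the limit of $k_j$ by the same letter. By \eqref{eq-T2}, the map $T_j$ converges locally uniformly to
\[
\hat Z=Z-\bar k_j\exp\Big(z+\frac{r_j}{2\pi}Z\Big),\qquad
\hat z+\frac{r_j}{2\pi}\hat Z=z+\frac{r_j}{2\pi}Z .
\]
This is a holomorphic automorphism of $\C^2$. Moreover, $T_\infty$ converges to $(z,Z)\mapsto(z+Z,Z)$. Hence $F_n$ converges to the composition of these automorphisms, and the claim is proved.

Every infinite sequence of admissible integers has a subsequence along which the $k_j$ converge. By Theorem \ref{th-cr}, for all but finitely many admissible $n$ the map $F_n$ has a hyperbolic fixed point whose stable and unstable manifolds cross. By Lemma \ref{lem-adm} there are infinitely many admissible $n$, and every large $n$ is admissible when $d=1$. The proof is complete. \qed

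\begin{remark}
The theorem gives no lower bound for the entropy, and the chaotic sets it finds may be extremely thin. The assumption that $p$ is a trigonometric polynomial is used to locate the complex zeros of $n+P'$. Whether every nonzero continuous forcing with mean value zero makes the pendulum chaotic is not settled here.\hfill$\lhd$
\end{remark}

\end{document}
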